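\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Rmk}[equation]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Hilb}{Hilb}

\begin{document}

\title{The number of cubic and quartic points of bounded height in the plane}
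\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Hilb^n\PP^2$ be the Hilbert scheme of $n$ points in the plane. For $n=3$ and $4$, we prove Manin's conjecture for $\Hilb^n\PP^2$ over $\Q$, with Peyre's constant, for the anticanonical height induced by the Weil height. That is, we give an asymptotic formula for the number of points of degree $n$ and bounded height in $\PP^2$ which have Galois group $S_n$ and do not lie on a line. We also determine the distribution of the discriminants of their fields of definition. The results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

For a closed point $x$ of $\PP^2_\Q$ of degree $n$, let $K$ be its residue field, let $\alpha_1,\alpha_2,\alpha_3\in K$ be its coordinates, and let $\fa$ be the fractional ideal which they generate. The height of $x$ is
$$
H(x)=\frac1{\Nm\fa}\prod_{\sigma:K\to\C}\max_i|\sigma\alpha_i| .
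$$
For a fixed field $K$, Schanuel \cite{Sc} counted the points with $H(x)\le B$. Schmidt \cite{S2} let $K$ run through all quadratic fields and obtained
\begin{equation}\label{schmidt}
\#\{x:\deg x=2,\ H(x)\le B\}\sim\frac{24+2\pi^2}{\zeta(3)^2}\,B^3\log B .
\end{equation}
A closed point of degree $n$ is a rational point of $\cH_n=\Hilb^n\PP^2$, and $H^3$ is an anticanonical height on $\cH_n$. Le Rudulier \cite{LR} showed that (\ref{schmidt}) is Manin's conjecture \cite{FMT} for $\cH_2$, with Peyre's constant \cite{Pe1}, once a thin set is removed. (See \cite{Pe2,LST} for the thin set form of the conjecture.) The case of two points was taken further by M\^anz\u a\c teanu \cite{Ma}, by Kass and Thorne \cite{KT}, and by Balestrieri, Destagnol, Lyczak, Park and Rome \cite{BDLPR}.

For $n\ge3$, the conjecture predicts $cB^3\log B$ points of degree $n$ outside a thin set. Each rational line carries $\gg B^{n+1}$ points, so collinear points must be excluded. Guignard \cite{Gu} proved the bound $O(B^{3+\epsilon})$ for the remaining cubic points (see the discussion in \cite{ESZB}). The asymptotic formulas of Gao \cite{Ga} and Widmer \cite{Wi} require the dimension of the projective space to exceed the degree. To our knowledge, the conjecture was not known for $\cH_n$ for any $n\ge3$. The varieties $\cH_3$ and $\cH_4$ have dense $PGL_3$-orbits, but the stabilizers are disconnected, and the recent theorem of Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} does not apply.

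In this paper we settle the cases $n=3,4$. An $S_n$-field is a field of degree $n$ whose Galois closure has group $S_n$, and $d_K$ denotes the absolute value of the discriminant of $K$. Let $\cX_n$ be the set of closed points whose residue field is an $S_n$-field and whose coordinates are linearly independent over $\Q$. Let $N_n(B)$ be the number of $x\in\cX_n$ with $H(x)\le B$, and let $N_n(B;a,b)$ be the number of those with $B^a<d_K\le B^b$.

\begin{Thm}\label{main}
Let $n=3$ or $4$, and let $\tau$ be the Tamagawa number of $\cH_n$, given in Section \ref{Peyre}. As $B\to\infty$,
$$
N_n(B)\sim\frac{n-1}{6}\,\tau B^3\log B ,
$$
as predicted by Manin and Peyre. Moreover, for fixed $0\le a<b\le n-1$,
\begin{equation}\label{refined}
N_n(B;a,b)\sim\frac{b-a}{6}\,\tau B^3\log B .
\end{equation}
\end{Thm}

For example,
$$
N_3(B)\sim(96+24\pi^2)\prod_p\Big(1-\frac1p\Big)^2\Big(1+\frac2p+\frac5{p^2}+\frac6{p^3}+\frac5{p^4}+\frac2{p^5}+\frac1{p^6}\Big)B^3\log B .
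$$
For $n=3$ the condition on the Galois group can be dropped (Corollary \ref{cubic}).

We sort the points by $d_K$. For $d_K\le B^{2-\epsilon}$ we prove Schanuel's formula uniformly in $K$ and then sum over $K$, as in \cite{S2,BDLPR} for $n=2$. This suffices for $n=3$. For $n=4$, one third of the points have $d_K>B^2$, and a new argument is needed. In that range the $SL_3(\Z)$-orbits of points with field $K$ correspond essentially to the ideals of $K$ of norm at most $B^3/d_K$. This bound may be a small power of $d_K$, but a zero density theorem lets us count such ideals for almost all $K$. Independently, we produce points as base loci of pencils of conics, as in Bhargava's count of quartic fields \cite{B1}, but with the two conics sharing a line modulo a large integer. This gives only a lower bound. However, the lower bound accounts for all the orbits, and therefore it is an asymptotic formula.

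In Section \ref{Peyre}, we compute the predicted constant. In Section \ref{Fields}, we average the ideal counting function over $S_n$-fields. There we use a technique of Cho and Kim \cite{CK2,CK3}: local conditions control the small primes, the Kowalski--Michel theorem controls the large primes, and the exceptional fields are bounded crudely.

In Section \ref{Bounds}, we prove upper bounds for a single field. The two ranges of $d_K$ are treated in Sections \ref{Small} and \ref{Large}, and they are combined in Section \ref{Proof}. In the Appendix, we show that most of the lattices of conics used in Section \ref{Large} are not too skew.

\section{Peyre's constant for $\cH_n$}\label{Peyre}

From now on $n=3$ or $4$. The variety $\cH_n$ is smooth, projective and rational over $\Q$. Its Picard group has a basis $\mathsf H,\mathsf D$, where $\mathsf H$ is the class of the schemes meeting a fixed line and $2\mathsf D$ is the class of the nonreduced schemes \cite{Fo}. The anticanonical class is $3\mathsf H$. The effective cone is spanned by $\mathsf D$ and $\frac{n-1}2\mathsf H-\mathsf D$ \cite[\S10]{ABCH}. Hence Peyre's invariants are
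$$
\alpha(\cH_n)=\int_0^\infty e^{-3h}\,\frac{n-1}2\,h\,dh=\frac{n-1}{18},\qquad \beta(\cH_n)=1
$$
(compare \cite{Ma}), and weak approximation holds. The predicted number of points with $H^3\le B^3$ is $\frac{n-1}{18}\tau B^3\log B^3$. The complement of $\cX_n$ in $\cH_n(\Q)$ is thin. Indeed, it consists of nonreduced schemes, collinear schemes, and points which lift to $(\PP^2)^n/G'$ for a proper subgroup $G'$ of $S_n$.

A reduced scheme with geometric points $x_1,\dots,x_n$, written as vectors, has the Chow form $F(\ell)=\prod_i\ell(x_i)$, where $\ell$ is a variable linear form. For a place $v$ of $\Q$, put $\|F\|_v=\prod_i\max_j|x_{ij}|_v$. For $x\in\cX_n$, Gauss's lemma shows that $F_x=\Nm\fa^{-1}\prod_\sigma\ell(\sigma\alpha)$ is a primitive integral form, and $H(x)=\|F_x\|_\infty$. In the coordinates $x_i=(1,y_i,z_i)$, the Tamagawa measure on $\cH_n(\Q_v)$ is
\begin{equation}\label{tam}
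d\tau_v=\|F\|_v^{-3}\,|dy_1\wedge dz_1\wedge\dots\wedge dy_n\wedge dz_n|_v .
\end{equation}
We also write $\tau_v$ for its total mass. Then $\tau=\tau_\infty\tau_f$, where $\tau_f=\prod_p(1-1/p)^2\tau_p$.

Let $E$ run through the \'etale $\Q_v$-algebras of degree $n$. Put $\theta(E)=1/|\Aut E|$ if $v=\infty$, and $\theta(E)=|d_E|_p/|\Aut E|$ if $v=p$. In the latter case let $\zeta_E(s)=\prod_{\mathfrak p}(1-\Nm\mathfrak p^{-s})^{-1}$ be the zeta function of the maximal order of $E$. The schemes with algebra $E$ are covered $|\Aut E|$ times by $\PP^2(E)$, apart from a null set. If $y,z\in E$ are written in a basis of $E$, the Jacobian in (\ref{tam}) is the discriminant of that basis. The integral of $\max(1,|y|,|z|)^{-3}$ over $\R^2$ is $12$, and that of $\max(1,|y|,|z|)^{-6}$ over $\C^2$ is $3\pi^2$. The corresponding integral over $E_{\mathfrak p}^2$ is $1+\Nm\mathfrak p^{-1}+\Nm\mathfrak p^{-2}$. Therefore
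\begin{equation}\label{local}
\tau_\infty=\sum_E\theta(E)\,12^{r_1}(12\pi^2)^{r_2},\qquad
\tau_p=\sum_E\theta(E)\frac{\zeta_E(1)}{\zeta_E(3)},
\end{equation}
where $E=\R^{r_1}\times\C^{r_2}$ in the first sum.

By the mass formula of Serre and Bhargava \cite{B2}, $\tau_p$ is the coefficient of $t^n$ in $\prod_{e\ge1}\prod_{i=0}^2(1-p^{1-e-i}t^e)^{-1}$. (The relation between this mass formula and Hilbert schemes is due to Wood and Yasuda \cite{WY}.) The values are as follows, with $u=1/p$.

\begin{center}\small
\begin{tabular}{|c|c|c|}
\hline
$n$ & $\tau_\infty$ & $\tau_p$\\ \hline
$3$ & $288+72\pi^2$ & $1+2u+5u^2+6u^3+5u^4+2u^5+u^6$\\ \hline
$4$ & $864+432\pi^2+18\pi^4$ & $1+2u+6u^2+10u^3+13u^4+10u^5+6u^6+2u^7+u^8$\\ \hline
\end{tabular}
\end{center}

\section{Counting ideals on average over $S_n$-fields}\label{Fields}

Let $\cF(X)$ be the set of isomorphism classes of $S_n$-fields with $d_K\le X$. Let $a_K(m)$ be the number of ideals of norm $m$, and let $\kappa_K$ be the residue of $\zeta_K(s)$ at $s=1$. Put
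$$
A_K(y)=\sum_{m\le y}a_K(m),\qquad M_K=\sup_{y>0}\frac{A_K(y)}y\ \ge\ \max(1,\kappa_K).
$$
Write $L(s,\rho_K)=\zeta_K(s)/\zeta(s)$ and $\log L(s,\rho_K)=\sum c_K(m)m^{-s}$. The coefficients $c_K(m)$ are bounded and supported on prime powers, and $c_K(p)=a_K(p)-1$.

\subsection{Local conditions}

\begin{Thm}\label{count}
Let $S$ be a finite set of primes, and fix \'etale algebras $E_v$ for $v\in S\cup\{\infty\}$. The number of $K\in\cF(X)$ with $K\otimes\Q_v\cong E_v$ for these $v$ is asymptotic to
$$
\frac X2\,\theta(E_\infty)\prod_{p\in S}\Big(1-\frac1p\Big)\theta(E_p)\prod_{p\notin S}\Big(1-\frac1p\Big)\sum_E\theta(E).
$$
There are constants $\gamma,\gamma'>0$ such that, if we prescribe only the splitting types of two primes $p\neq p'$, then the corresponding formula holds with an error $O((pp')^\gamma X^{1-\gamma'})$.
\end{Thm}

The first part is due to Davenport and Heilbronn \cite{DH} and Bhargava \cite{B1}; this form is \cite[Theorem 1.3]{B3}. For the second part, see \cite{TT} for $n=3$ and \cite{CK1} for $n=4$; both are stated in \cite[\S2]{CK3}.

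The unramified algebra with Frobenius class $C$ has $\theta(E)=|C|/n!$, and the ramified algebras have total mass $1/p+O(p^{-2})$. The character of $\rho_K$ has mean zero on $S_n$. Hence for $p\ne p'$,
$$
\sum_{K\in\cF(X)}c_K(p)c_K(p')\ll \frac X{pp'}+(pp')^\gamma X^{1-\gamma'} .
$$
It follows that if $Z$ is a fixed power of $\log X$ and $1\le z<z'\le Z$, then
\begin{equation}\label{var}
\sum_{K\in\cF(X)}\Big(\sum_{z<p\le z'}\frac{c_K(p)}p\Big)^2\ll\frac Xz .
\end{equation}

\subsection{Zero-free regions}

The functions $L(s,\rho_K)$ are cuspidal automorphic $L$-functions of $GL_{n-1}/\Q$, of conductor $d_K$, which satisfy the Ramanujan conjecture. For $n=4$ this follows from \cite{Tu,GJ}, since $\rho_K$ is a quadratic twist of the adjoint of an octahedral representation. They are distinct for distinct $K$ \cite{Per}. We apply the theorem of Kowalski and Michel \cite[Theorem 2]{KM} to each signature. It gives a constant $c$ such that, for fixed $\sigma\in[\frac34,1)$ and all $T\ge2$, these functions for $K\in\cF(X)$ have altogether $O(T^cX^{c(1-\sigma)})$ zeros in $[\sigma,1]\times[-T,T]$.

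So there is a fixed $\delta>0$ such that all but $O(X^{1/2})$ fields in $\cF(X)$ satisfy
$$
L(s,\rho_K)\ne0\quad\text{for } \Re s\ge1-\delta,\ |\Im s|\le X^\delta .
$$
We call these fields \emph{good}. Put $Z=(\log X)^{10/\delta}$.

The following approximation is standard (see \cite{Du,CK2}). For good $K$, the Borel--Carath\'eodory theorem gives $\log L(s,\rho_K)\ll\log X$ for $\Re s\ge1-\delta/2$, $|\Im s|\le X^\delta/2$. Apply Perron's formula at height $X^\delta/4$, and move the contour to the left edge of this region. We obtain
\begin{equation}\label{short}
\log L(s,\rho_K)=\sum_{m\le y}\frac{c_K(m)}{m^s}+O\Big(\frac1{\log X}\Big)
\end{equation}
for $Z\le y\le X^2$, $\Re s\ge1-\delta/20$ and $|\Im s|\le X^\delta/4$. Since $Z^{\delta/20}=(\log X)^{1/2}$, the choice $y=Z$ shows that $L(s,\rho_K)\ll X^\epsilon$ in this region.

\begin{Prop}\label{ideals}
(a) For fixed $\eta>0$, good $K$ and $y\ge X^\eta$, we have $A_K(y)=\kappa_Ky+O_\eta(y/\log X)$.

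(b) We have $M_K\ll(\log X)^3$ for all $K\in\cF(X)$, and $\sum_{K\in\cF(X)}M_K^2\ll X$.
\end{Prop}

\begin{proof}
Suppose first that $y\ge X^2$. We use Perron's formula at height $y^{1/4}$ and the convexity bound on the critical line. For every $K\in\cF(X)$ this gives
\begin{equation}\label{landau}
A_K(y)=\kappa_Ky+O(d_K^{1/4}y^{3/4+\epsilon})=\kappa_Ky+O(y^{9/10}).
\end{equation}
For good $K$ and $X^\eta\le y\le X^2$, we use instead the height $T=X^{\eta\delta/80}$ and the line $\Re s=1-\delta/20$. The error is $\ll X^\epsilon(yT^{-1/2}+y^{1-\delta/20}T)$. This proves (a).

By (\ref{landau}), $M_K\ll\sup_{y\le X^2}A_K(y)/y$. The bound of $a_K(m)$ by the $n$-fold divisor function now gives $M_K\ll(\log X)^3$. So the fields which are not good may be ignored in the second moment. By \cite[Theorem 01]{HT}, for $y\geq 2$,
$$
A_K(y)\ll\frac y{\log y}\sum_{m\le y}\frac{a_K(m)}m\ll y\exp\Big(\sum_{p\le y}\frac{c_K(p)}p\Big).
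$$
For good $K$ and $y\le X^2$, the primes $p>Z$ contribute $O(1)$ to the last sum, by (\ref{short}).

For $j\ge1$, let $P_j(K)$ be the sum of $c_K(p)/p$ over $p\le Z$ with $2^j<\log p\le2^{j+1}$. Every partial sum of $P_j(K)$ is $O(1)$. Let $J(K)$ be the largest $j$ with $|P_j(K)|>j^{-2}$, or $0$ if there is none. Then $M_K\ll e^{O(J(K))}$. By (\ref{var}), the number of $K$ with $J(K)=j\ge1$ is $\ll Xj^4e^{-2^j}$. Summing over $j$ proves (b).
\end{proof}

By (b) and a dyadic decomposition, for $1\le X\le X'$,
\begin{equation}\label{Msum}
\sum_{X<d_K\le X'}\frac{M_K}{d_K}\ll1+\log\frac{X'}X .
\end{equation}

\subsection{Mean value of the residue}

Let $w_v\ge0$ be functions on the \'etale $\Q_v$-algebras of degree $n$, with $w_p=1+O(p^{-2})$. Put $w(K)=\prod_vw_v(K\otimes\Q_v)$ and
$$
c(w)=\frac12\sum_E\theta(E)w_\infty(E)\ \prod_p\Big(1-\frac1p\Big)^2\sum_E\theta(E)\zeta_E(1)w_p(E).
$$

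\begin{Prop}\label{mean}
For fixed $0\le a<b$, as $K$ runs through $S_n$-fields,
$$
\sum_{B^a<d_K\le B^b}\frac{\kappa_Kw(K)}{d_K}\sim c(w)(b-a)\log B .
$$
\end{Prop}

\begin{proof}
Let $W_z(K)$ be the product of $w_\infty(E_\infty)$ and the factors $(1-1/p)\zeta_{E_p}(1)w_p(E_p)$ for $p\le z$, where $E_v=K\otimes\Q_v$. By Theorem \ref{count}, $X^{-1}\sum_{K\in\cF(X)}W_z(K)$ has a limit as $X\to\infty$, and this limit tends to $c(w)$ as $z\to\infty$. The corresponding limit for $W_z^2$ is bounded independently of $z$, because its local factors are $1+O(p^{-2})$.

By (\ref{short}), for good $K$,
$$
\kappa_Kw(K)=W_z(K)\exp\Big(\sum_{z<p\le Z}\frac{c_K(p)}p+O\Big(\frac1z+\frac1{\log X}\Big)\Big).
$$
By (\ref{var}), the exponential is $1+O(z^{-1/4})$ for all but $O(Xz^{-1/2})$ fields, once $X$ is large in terms of $z$. These fields, together with the fields which are not good, contribute $O(Xz^{-1/4})$ to the sums of $W_z(K)$ and of $\kappa_Kw(K)$. This follows from Cauchy's inequality and Proposition \ref{ideals}(b). Hence $\sum_{K\in\cF(X)}\kappa_Kw(K)=(c(w)+o(1))X$, and we conclude by partial summation.
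\end{proof}

\section{Bounds on $N_K(B)$}\label{Bounds}

Let $K$ be a cubic field or an $S_4$-field, and write $d=d_K$. Let $N_K(B)$ be the number of points of $\PP^2(K)$ with height at most $B$ and linearly independent coordinates. An $S_n$-field has no proper subfield other than $\Q$ and no nontrivial automorphism. So $N_n(B)=\sum_KN_K(B)$, the sum being over $S_n$-fields.

We use the following facts about a lattice $L$ of rank $r$ with successive minima $\lambda_1,\dots,\lambda_r$ \cite{Ca}.
\begin{itemize}
\item We have $\prod\lambda_i\asymp\det L$, and the first minimum of the dual lattice is $\asymp1/\lambda_r$.
\item There are $\ll\prod\max(1,T/\lambda_i)$ vectors of length at most $T$.
\item A symmetric convex body which contains $r$ independent vectors of $L$ contains $O(\vol/\det L)$ vectors of $L$.
\item If $\Phi$ is a fixed Riemann integrable function of compact support, then the sum of $\Phi(y/T)$ over any translate of $L$ is $(\int\Phi+o(1))T^r/\det L$, uniformly as $\lambda_r/T\to0$.
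\end{itemize}

\subsection{Integration over the Arakelov class group}

Give $K_\infty=K\otimes\R$ the norm $(\sum_\sigma|y_\sigma|^2)^{1/2}$, so that an ideal $\fa$ has covolume $\sqrt d\,\Nm\fa$. Fix an infinite place $v_0$, and let $n_v$ be the local degrees. Consider the pairs $(\fa,u)$, where $\fa$ is a fractional ideal, $u\in K_\infty$ has positive components, and $\Nm u\,\Nm\fa=1$. Let $\mathcal C_K$ be the quotient by the relation $(\fa,u)\sim(\xi\fa,u/|\xi|)$, $\xi\in K^\times$. The measure $\prod_{v\ne v_0}d\log u_v^{n_v}$ induces a measure $\nu$ on $\mathcal C_K$, whose total mass is the class number times the regulator, $h_KR_K$. A class determines the lattice $L=u\fa$ of covolume $\sqrt d$, up to multiplication by an element whose components have modulus $1$.

For $y\in K_\infty^3$, put $\|y\|_v=\max_i|y_{i,v}|$ and $\|y\|=\prod_v\|y\|_v^{n_v}$. Define the bounded set
$$
\mathcal R=\{y:\ 0<\|y\|\le1,\quad 0\le n_v\log(\|y\|_v/\|y\|^{1/n})<1\ \text{ for } v\ne v_0\}.
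$$
The volume of $\|y\|_v^{n_v}\le t$ is $8t^3$ at a real place and $(2\pi)^3t^3$ at a complex place. Hence $\vol\mathcal R=3^{r_1+r_2-1}8^{r_1}(2\pi)^{3r_2}$. The only roots of unity in $K$ are $\pm1$, so the class number formula gives
\begin{equation}\label{schanuel}
\frac{h_KR_K\vol\mathcal R}{2d^{3/2}}=\frac{12^{r_1}(12\pi^2)^{r_2}\kappa_K}{3d}.
\end{equation}

Put $N_K^*(B)=\sum_\fb N_K(B/\Nm\fb)$, where $\fb$ runs through the integral ideals. This counts, modulo $K^\times$, the pairs $(\fa,\alpha)$ in which $\alpha\in\fa^3$ is an independent triple with $\|\alpha\|\le B\,\Nm\fa$. For each such pair, the set of $u$ with $u\alpha\in B^{1/n}\mathcal R$ has measure $1$. Therefore
\begin{equation}\label{unfold}
N_K^*(B)=\frac12\int_{\mathcal C_K}\#\{\text{independent triples in }L^3\cap B^{1/n}\mathcal R\}\,d\nu .
\end{equation}

\subsection{Cubic fields}

If the integrand in (\ref{unfold}) is nonzero, then $\lambda_3(L)\ll B^{1/3}$. In that case $d\ll B^2$, and the integrand is $\ll(B/\sqrt d)^3$. Hence
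\begin{equation}\label{cubicbound}
N_K(B)\ll\kappa_KB^3/d,\qquad N_K(B)=0\ \text{ unless } d\ll B^2 .
\end{equation}

\subsection{Quartic fields}\label{quartic}

Let $Y\subset\cH_4$ be the open set of four distinct points with no three collinear. Let $G=PGL_3$ and $\Gamma=G(\Z)=SL_3(\Z)$. For $F=\prod\ell(x_i)$, put
$$
I(F)=\prod_{i<j<k}\det(x_i,x_j,x_k).
$$
This is symmetric in the $x_i$ and of degree $3$ in each. So it is an $SL_3$-invariant function of $F$, homogeneous of degree $3$.

Let $x$ be a point of $Y$ over $\Q$ or $\Q_v$, with algebra $E$. Its coordinates span a hyperplane $\{y:\Tr(\beta y)=0\}$ of $E$. The components of $\beta$ are the coefficients of the linear relation among the four points, so $\beta\in E^\times$. (For $x\in\cX_4$ we have $\beta\ne0$ in a field, whence $\cX_4\subset Y(\Q)$.) After multiplying by $\beta$, the coordinates form a basis of $E^0=\ker\Tr$. Hence the $G(\Q)$-orbits and the $G(\Q_v)$-orbits on $Y$ correspond to the algebras $E$, and the stabilizers are the groups $\Aut E$. In particular, $\Gamma$ acts freely on $\cX_4$. Its orbits with field $K$ correspond to the lattices $L$ in $K^0$, up to rational scaling.

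Let $L$ be a lattice in $E^0$, over $\Z$ or $\Z_p$. Let $\fa$ be the ideal which it generates over the maximal order, and let $\fd$ be the different. Scale $L$ so that $\Tr\fa$ is $\Z$ or $\Z_p$, respectively. Then $\fc=\fa\fd$ is an integral ideal. Put
$$
k=[E^0\cap\fa:L],\qquad m(L)=k^4\,\Nm\fc .
$$
Take a basis $\alpha_1,\alpha_2,\alpha_3$ of $L$, and $\alpha_0\in\fa$ of trace $1$. These four elements span a sublattice of index $k$ in $\fa$. Adding the four rows of the matrix $(\sigma\alpha_i)$ shows that each $3\times3$ minor of $(\sigma\alpha_i)_{1\le i\le3}$ equals its determinant, up to sign. In the global case, these minors therefore have absolute value $\Delta=k\sqrt d\,\Nm\fa$. Writing $m(x)=m(L)$, we obtain
\begin{equation}\label{inv}
I(x):=|I(F_x)|=\Delta^4/\Nm\fa^3=m(x)\,d_K .
\end{equation}
The same computation over $\Q_p$ gives
\begin{equation}\label{invp}
|I(F)|_p\,\|F\|_p^{-3}=|d_E|_p/m(L).
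\end{equation}

\begin{Lem}\label{orbit}
The orbit $\Gamma x$ of $x\in\cX_4$ contains $O((B^3/I(x))^{3/4})$ points of height at most $B$. It contains none unless $I(x)\ll B^3$.
\end{Lem}

\begin{proof}
The second claim is Hadamard's inequality. For the first, we count the bases $\alpha$ of $L$ with $\|\alpha\|\le T$, where $T=B\,\Nm\fa$. Each of them lies in a box $|y_\sigma|\le T^{1/4}u_\sigma$, where the $u_\sigma=u_{\bar\sigma}$ are powers of $2$ with $1\le\prod u_\sigma\le16$. There are $O((1+j)^3)$ boxes with $\max u_\sigma=2^j$, and $j\geq 0$. Such a box meets the hyperplane $\Tr=0$ in a set of volume $\ll2^{-j}T^{3/4}$, while $\det L=2\Delta$. So it contains $\ll(2^{-j}T^{3/4}/\Delta)^3$ bases of $L$. We sum over $j$, and note that $T^3/\Delta^4=B^3/I(x)$.
\end{proof}

Let $b_K(m)$ be the number of $\Gamma$-orbits with field $K$ and $m(x)=m$. For an \'etale $\Q_p$-algebra $E$, put $Z_E(s)=\sum_Lm(L)^{-s}$, where $L$ runs through the lattices in $E^0$ up to scaling.

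\begin{Lem}\label{bK}
We have $\sum b_K(m)m^{-s}=\prod_pZ_{K\otimes\Q_p}(s)$. Moreover $b_K(p)=a_K(p)$, and $b_K(p^j)\ll(j+1)^4p^{2\lfloor j/4\rfloor}$.
\end{Lem}

\begin{proof}
We work over $\Z_p$. A class $L$ is determined by $\fc$ and by a sublattice of index $k$ in $E^0\cap\fc\fd^{-1}$. There are $O(k^2)$ such sublattices, which gives the upper bound.

Now let $\Nm\fc=1$ or $p$, and put $\fa=\fc\fd^{-1}$. Then $\Tr\fa=\Z_p$. We claim that $L=E^0\cap\fa$ generates $\fa$. If not, then $L\subset\fq\fa$ for a prime ideal $\fq$. Since the trace identifies $\fa/L$ with $\Z_p$, this forces $\Nm\fq=p$ and $\Tr(\fq\fa)\subset p\Z_p$. Thus $p\mid\fq\fc$, which is impossible because $\Nm(\fq\fc)\le p^2$. Hence $Z_E(s)=1+a_K(p)p^{-s}+\cdots$ for $E=K\otimes\Q_p$.

Finally, a class of lattices in $K^0$ is the same as a collection of local classes, almost all with $m=1$. This gives the Euler product.
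\end{proof}

It follows that $b_K=a_K*g_K$, where $g_K$ is multiplicative, $g_K(p)=0$, and $g_K(p^j)$ obeys the same bound as $b_K(p^j)$. So, uniformly in $K$,
\begin{equation}\label{gK}
\sum_m\frac{|g_K(m)|}{m^{4/5}}\ll1,\qquad\sum_{m\text{ squarefull}}\frac{b_K(m)}{m^{4/5}}\ll1 .
\end{equation}
The first bound gives $\sum_{m\le y}b_K(m)\ll M_Ky$. The second shows that the terms in which the squarefull part of $m$ exceeds $z$ contribute $\ll z^{-1/5}M_Ky$. We now sum the bound $(B^3/md)^{3/4}$ of Lemma \ref{orbit} over the orbits, by partial summation. Together with (\ref{cubicbound}), this proves the following.

\begin{Prop}\label{upper}
Let $K$ be an $S_n$-field, $n=3,4$, and let $B>0$.

(a) We have $N_K(B)\le N_K^*(B)\ll M_KB^3/d_K$, and $N_K(B)=0$ unless $d_K\ll B^{n-1}$.

(b) Let $n=4$. Among the points counted by $N_K(B)$, the number with $I(x)\le\epsilon B^3$ is $O(\epsilon^{1/4}M_KB^3/d_K)$. The number for which $m(x)$ has a square divisor larger than $z$ is $O(z^{-1/5}M_KB^3/d_K)$.
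\end{Prop}

In particular, by (\ref{Msum}),
\begin{equation}\label{global}
N_n(B)\ll B^3\log(2+B).
\end{equation}

\section{Points with small discriminant}\label{Small}

Let $K$ be an $S_n$-field with $d=d_K\le B^b$, where $b<2$ is fixed. We evaluate (\ref{unfold}).

We first bound the measure of the skew lattices. Suppose that $\lambda_n(u\fa)\ge t$. The dual lattice of $u\fa$ is the complex conjugate of $u^{-1}\fa^{-1}\fd^{-1}$. So there is a nonzero $\beta\in\fa^{-1}\fd^{-1}$ such that $u^{-1}\beta$ has length $O(1/t)$. We may change the representative of the class so that $\beta=1$. Then $\fc=\fa\fd$ is integral, $u_\sigma\ge t/C$ for an absolute constant $C$, and $\Nm u=d/\Nm\fc$. With $y=C^nd/t^n$, we obtain
\begin{equation}\label{cusp}
\nu\{L:\lambda_n(L)\ge t\}\ll\sum_{\Nm\fc\le y}\Big(1+\log\frac y{\Nm\fc}\Big)^{n-1}\ll\frac{M_Kd}{t^n}.
\end{equation}

If $\lambda_n(L)\le B^{1/n}/\log B$, the integrand in (\ref{unfold}) is $(1+o(1))B^3d^{-3/2}\vol\mathcal R$, because the dependent triples form a closed null set. For every $L$, the integrand vanishes unless $\lambda_3(L)\ll B^{1/n}$. So it is always
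$$
\ll B^3d^{-3/2}\max\big(1,\lambda_n(L)/B^{1/n}\big)^{3(n-3)} .
$$
We have $3(n-3)<n$ for $n=3,4$. Summing (\ref{cusp}) over dyadic values $t\ge B^{1/n}/\log B$, we see that the remaining classes contribute $O(M_KB^2d^{-1/2}(\log B)^n)$. The same bound holds for their contribution to the main term. This bound is $o(M_KB^3/d)$, since $b<2$. By (\ref{schanuel}),
$$
N_K^*(B)=\frac{12^{r_1}(12\pi^2)^{r_2}\kappa_K}{3d}B^3+o\Big(\frac{M_KB^3}d\Big),
$$
uniformly in $K$.

Now $N_K(B)=\sum_\fb\mu(\fb)N_K^*(B/\Nm\fb)$. By Proposition \ref{upper}(a), the terms with $\Nm\fb>z$ contribute $O(M_KB^3/(zd))$. Letting $z$ tend to infinity slowly, we obtain
$$
N_K(B)=\frac{\kappa_Kw(K)}{3d}B^3+o\Big(\frac{M_KB^3}d\Big),\qquad w(K)=\frac{12^{r_1}(12\pi^2)^{r_2}}{\zeta_K(3)} .
$$
By (\ref{local}), $c(w)=\tau/2$. We sum over $K$ by Proposition \ref{mean} and (\ref{Msum}), and arrive at the following result.

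\begin{Prop}\label{small}
The formula $(\ref{refined})$ holds for $n=3,4$ and $0\le a<b<2$.
\end{Prop}

\section{Quartic points with large discriminant}\label{Large}

In this section $n=4$, and $2<a<b<3$ are fixed. In the coordinates of (\ref{tam}), the form
$$
\omega=I(F)^{-1}dy_1\wedge dz_1\wedge\dots\wedge dy_4\wedge dz_4
$$
is a $G$-invariant volume form on $Y$, defined over $\Q$. We have
\begin{equation}\label{phi}
d\tau_v=\phi_v\,|\omega|_v,\qquad\phi_v(x)=|I(F)|_v\,\|F\|_v^{-3}.
\end{equation}
For $x\in\cX_4$, the condition $H(x)\le B$ is equivalent to $I(x)/B^3\le\phi_\infty(x)$. Define measures on $Y(\R)\times(0,\infty)$ by
$$
\xi_B=\frac1{(b-a)B^3\log B}\sum_{\substack{x\in\cX_4\\ B^a<d_K\le B^b}}\delta_{(x,\,I(x)/B^3)},\qquad
\xi=\frac{\tau_f}6\,|\omega|_\infty\,dt .
$$
Both are $\Gamma$-invariant. We will show that $\xi_B\to\xi$.

\subsection{The number of orbits}

The group $\Gamma$ acts properly on $Y(\R)$, and freely outside a null set. Let $v_\Gamma$ be the volume of $\Gamma\backslash Y(\R)$ for $|\omega|_\infty$.

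\begin{Lem}\label{mass}
Fix $t>0$. The number of $\Gamma$-orbits in $\cX_4$ with $B^a<d_K\le B^b$ and $I(x)\le tB^3$ is asymptotic to $\frac16\tau_fv_\Gamma\,t\,(b-a)B^3\log B$.
\end{Lem}

\begin{proof}
By (\ref{inv}), the field $K$ contributes $\sum_{m\le y}b_K(m)$, where $y=tB^3/d_K\ge tB^{3-b}$. Take $X=B^b$ in Section \ref{Fields}. Since $d_K>B^2$, the fields which are not good contribute $O(X^{1/2}B(\log B)^3)$, which is negligible.

For good $K$, write the sum as $\sum_mg_K(m)A_K(y/m)$. We use Proposition \ref{ideals}(a) for $m\le y^{1/2}$, and (\ref{gK}) for the other terms. This gives $\kappa_Kw(K)y+o(M_Ky)$, where $w_\infty=1$ and
$$
w_p(E)=Z_E(1)/\zeta_E(1)=1+O(p^{-2}).
$$
By Proposition \ref{mean} and (\ref{Msum}), the number of orbits is asymptotic to $c(w)t(b-a)B^3\log B$.

It remains to compute $c(w)$. The pullback of $\omega$ under an orbit map $G\to Y$ is an invariant form on $G$. It does not depend on the base point, since $G$ is unimodular. We use it to normalize the Haar measures on $G(\Q_v)$. The description of the orbits in Section \ref{quartic}, with (\ref{invp}) and (\ref{phi}), gives
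$$
\tau_p=\vol(G(\Z_p))\sum_E\theta(E)Z_E(1),\qquad v_\Gamma=\vol(\Gamma\backslash G(\R))\sum_E\theta(E).
$$
The group $PGL_3$ has class number $1$ and Tamagawa number $3$ \cite{We}. Hence $\vol(\Gamma\backslash G(\R))\prod_p\vol(G(\Z_p))=3$, and $c(w)=\tau_fv_\Gamma/6$.
\end{proof}

\subsection{Pencils of conics}

Let $V\subset\mathbb A^{12}$ be the set of pairs $Q=(Q_1,Q_2)$ of ternary quadratic forms which meet in four distinct points. The map $\pi:V\to Y$, which sends a pair to its base locus, is a $GL_2$-torsor. The resultant $\Ch(Q)(\ell)=\mathrm{Res}(Q_1,Q_2,\ell)$ is a Chow form of $\pi(Q)$. Its coefficients are integral polynomials in $Q$, and $\Ch(gQ)=(\det g)^2\Ch(Q)$ for $g\in GL_2$. Thus $\Ch(Q)$ depends only on $Q_1\wedge Q_2$. Over any field, it vanishes exactly when $Q_1$ and $Q_2$ have a common factor.

Let $x\in\cX_4$, and let $Q$ be a basis of the lattice of integral forms vanishing at $x$. Then $\Ch(Q)=\pm e(x)F_x$ for a positive integer $e(x)$. The $p$-part of $e(x)$ is $\|\Ch(Q)\|_p^{-1}$. The same definition, with a basis over $\Z_p$, gives a locally constant function $e_p$ on $Y(\Q_p)$.

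\begin{Lem}\label{content}
We have $m(x)=e(x)j^2$ for an integer $j=j(x)$.
\end{Lem}

\begin{proof}
Let $x_1,\dots,x_4$ be vectors in general position, and let $F=\prod\ell(x_i)$. Form the $4\times6$ matrix of the quadratic monomials in the $x_i$. Its maximal minors, with the usual signs, are the coordinates of a bivector $P$ which represents the pencil through the four points. We claim that $\Ch(P)=\pm I(F)F$.

Both sides are $SL_3$-covariant and of degree $4$ in each $x_i$. So it is enough to check the claim for the standard basis vectors and their sum. There $I(F)=\pm1$, and
$$
P=\pm X_1(X_2-X_3)\wedge X_2(X_1-X_3).
$$
These two forms are coprime modulo every prime. Hence $\Ch(P)$ is a primitive multiple of $F$, and the claim follows.

Now let the $x_i$ be the conjugates of $\alpha$, so that $F=\Nm\fa\,F_x$. Let $j$ be the index in $\fa^2$ of the lattice spanned by the products $\alpha_i\alpha_{i'}$. Then $P=\lambda\,Q_1\wedge Q_2$, where $\lambda^2=\pm j^2\Nm\fa^4d_K$. The claim becomes $j^2d_Ke(x)=I(x)$, and we apply (\ref{inv}).
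\end{proof}

Put $D(Q)=I(\Ch(Q))$, which has degree $12$ and satisfies $D(gQ)=(\det g)^6D(Q)$. Let $dg=(\det g)^{-2}\prod dg_{ij}$. The forms $dQ/D(Q)$ and $\omega\wedge dg$ on $V$ are invariant under $GL_2\times SL_3$, which acts transitively. So their ratio is a constant $c\in\Q^\times$. For every place $v$, it follows that
\begin{equation}\label{fibre}
\int_{V(\Q_v)}\Phi\,dQ=|c|_v\int_{Y(\Q_v)}\int_{GL_2(\Q_v)}\Phi(gQ_x)\,|D(gQ_x)|_v\,dg\,|\omega|_v ,
\end{equation}
where $Q_x$ is any point of $V(\Q_v)$ above $x$.

For a squarefree integer $q$, a \emph{line modulo $q$} is a linear form $\ell$ over $\Z/q\Z$ which is nonzero modulo each $p\mid q$, taken up to units. There are $\prod_{p\mid q}(p^2+p+1)$ of them. The integral quadratic forms which are divisible by $\ell$ modulo $q$ form a lattice $\Lambda_\ell$ of index $q^3$ in $\Z^6$.

\subsection{A lower bound}

\begin{Prop}\label{lower}
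Let $f\ge0$ be a continuous function of compact support on $Y(\R)\times(0,\infty)$. Then $\liminf_{B\to\infty}\xi_B(f)\ge\xi(f)$.
\end{Prop}

\begin{proof}
\emph{Step 1. Conditions at the small primes.} Let $S$ be the set of primes $p\le z$, where $z$ is so large that $c$ is an $S$-unit. Let $\tau_S=\prod_{p\in S}\tau_p$ be the product measure on $\prod_{p\in S}Y(\Q_p)$. Let $\Omega^*$ be the open subset on which some component is unramified with Frobenius a $4$-cycle, and another is unramified with Frobenius a $3$-cycle. Every rational point in $\Omega^*$ belongs to $\cX_4$. By (\ref{local}), the relative measure of $\Omega^*$ tends to $1$ as $z\to\infty$.

Let $\Omega\subset\Omega^*$ be compact and open. Divide it into finitely many compact open sets $\Omega_i$, on each of which $\prod_{p\in S}e_p$ has a constant value $e_i$. Let $\widetilde\Omega_i$ be the set of $Q\in\prod_{p\in S}\Z_p^{12}$ above $\Omega_i$ such that $Q_1,Q_2$ are independent modulo each $p\in S$. This set is compact and open. Since $|D(Q)|_p=\phi_p(\pi Q)\|\Ch(Q)\|_p^3$, the formulas (\ref{phi}) and (\ref{fibre}) give
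\begin{equation}\label{volp}
\vol\widetilde\Omega_i=e_i^{-3}\tau_S(\Omega_i)\prod_{p\in S}|c|_p(1-p^{-1})(1-p^{-2}).
\end{equation}

\emph{Step 2. Conditions at infinity.} Let $R>1$. Using the standard inner product on $\R^6$, put $\psi(Q)=\frac12$ if
$$
0<2\langle Q_1,Q_2\rangle<|Q_1|^2<|Q_2|^2<R|Q_1|^2 ,
$$
and $\psi(Q)=0$ otherwise. The sum of $\psi$ over the bases of any lattice of rank $2$ is at most $1$. Define $\Phi(Q)=\psi(Q)f(\pi Q,|D(Q)|)$ on $V(\R)$, and extend it by zero. It is Riemann integrable, with compact support.

Write $dg=dg_1\,d\rho/\rho$, where $\rho=|\det g|$. Then $SL_2(\Z)\backslash SL_2(\R)$ has volume $\zeta(2)$ for $dg_1$. The variable $t=|D(gQ_x)|$ is proportional to $\rho^6$, so $t\,d\rho/\rho=dt/6$. Hence by (\ref{fibre}),
\begin{equation}\label{volinf}
\int\Phi\,dQ=|c|\,\frac{\zeta_R}6\,I_f,\qquad I_f=\int f\,|\omega|_\infty\,dt,
\end{equation}
where $\zeta_R\to\zeta(2)$ as $R\to\infty$.

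\emph{Step 3. The lattice point count.} Choose $a',b'$ with $3-b<a'<b'<3-a$, and put $\eta=(1-b')/8>0$. Let $q$ run through the squarefree integers in $[B^{a'},B^{b'}]$ with no prime factor in $S$. Call a line $\ell$ modulo $q$ \emph{balanced} if $\lambda_6(\Lambda_\ell)\le q^{1/2}B^\eta$. Consider
$$
\Sigma=\sum_i\sum_q\ \sum_{\ell\text{ balanced}}\ \sum_{Q\in\Lambda_\ell^2\cap\widetilde\Omega_i}\Phi\big((e_iqB)^{-1/4}Q\big).
$$
We have $(e_iqB)^{1/4}\ge q^{1/2}B^{2\eta}$. Also $\widetilde\Omega_i$ is defined by congruences to a fixed modulus prime to $q$. So the inner sum is
$$
(e_iqB)^3q^{-6}\vol\widetilde\Omega_i\Big(\int\Phi\,dQ+o(1)\Big),
$$
uniformly in $q$ and $\ell$. Next,
$$
\sum_qq^{-3}\prod_{p\mid q}(p^2+p+1)\sim(b'-a')\log B\prod_{p\in S}(1-p^{-1})\prod_{p\notin S}(1-p^{-4}).
$$
By Proposition \ref{balanced} in the Appendix, the lines which are not balanced contribute $o(1)$ to this sum. We insert (\ref{volp}) and (\ref{volinf}). The constant $c$ cancels by the product formula, and we obtain
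\begin{equation}\label{Sigma}
\lim_{B\to\infty}\frac{\Sigma}{B^3\log B}=\frac{b'-a'}6\,\zeta_RI_f\,\tau_S(\Omega)\prod_{p\in S}(1-p^{-1})^2(1-p^{-2})\prod_{p\notin S}(1-p^{-4}).
\end{equation}

\emph{Step 4. Removal of the overcount.} Take a nonzero term of $\Sigma$, and let $x=\pi(Q)\in\cX_4$. Let $h$ be the index of $\Z Q_1+\Z Q_2$ in the lattice of all integral forms vanishing at $x$. Then $h$ has no prime factor in $S$, and $\Ch(Q)=\pm h^2e(x)F_x$. Since $Q_1,Q_2$ have a common factor modulo each $p\mid q$, we may write
$$
h^2e(x)=e_iqr ,
$$
where the positive integer $r$ has no prime factor in $S$. Here $h^2\mid qr$ and $q$ is squarefree, so $h\mid r$. The term equals $\psi(Q)f(x,r^3I(x)/B^3)$. As $f$ has compact support, $H(x)\ll_fB/r$.

Suppose that $r>1$, so that $r>z$. The triple $(x,r,h)$ determines $i$ and $q$. There are $O((h/h_0^2)^{1+\epsilon})$ sublattices of index $h$ which are divisible by $h_0$ and by no larger integer. For each of them, the number of choices of $\ell$ modulo a prime $p\mid q$ is at most $1$ if $p\nmid h$, at most $2$ if $p\nmid h_0$, and $p^2+p+1$ if $p\mid h_0$. So there are $O(h^{1+\epsilon})$ choices for the sublattice and $\ell$ together. By (\ref{global}), the terms with $r>1$ contribute
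$$
\ll_f\sum_{r>z}r^{1+\epsilon}(B/r)^3\log B\ll z^{-1/2}B^3\log B .
$$
The implied constant depends only on $f$.

Suppose that $r=1$. Then $h=1$, and $x$ determines $i$, $q$ and $\ell$. So $x$ contributes at most $f(x,I(x)/B^3)$. By (\ref{inv}) and Lemma \ref{content},
$$
d_K=\frac{I(x)}{e_iq\,j(x)^2},\qquad I(x)\asymp_fB^3 .
$$
By Proposition \ref{upper}(b) and (\ref{Msum}), only $o(B^3\log B)$ of these points have $j(x)^2>\log B$. The others satisfy $B^a<d_K\le B^b$ when $B$ is large. Therefore
$$
(b-a)\liminf_{B\to\infty}\xi_B(f)\ge\lim_{B\to\infty}\frac\Sigma{B^3\log B}-O_f(z^{-1/2}).
$$
In (\ref{Sigma}), let $\Omega$ exhaust $\Omega^*$, let $R\to\infty$, and let $a'\to3-b$, $b'\to3-a$. Finally let $z\to\infty$. Since $\zeta(2)\prod_{p\in S}(1-p^{-2})\to1$, the right side tends to $(b-a)\tau_fI_f/6=(b-a)\xi(f)$.
\end{proof}

\subsection{The matching upper bound}

Let $\bar\xi_B$ and $\bar\xi$ be the induced measures on $(\Gamma\backslash Y(\R))\times(0,\infty)$. For $f$ as in Proposition \ref{lower}, put $\bar f(x,t)=\sum_{\gamma\in\Gamma}f(\gamma x,t)$. Then $\xi_B(f)=\bar\xi_B(\bar f)$ and $\xi(f)=\bar\xi(\bar f)$. Every nonnegative continuous function of compact support on the quotient has the form $\bar f$. So by monotone convergence, Proposition \ref{lower} gives
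$$
\liminf\bar\xi_B(g)\ge\bar\xi(g)
$$
for every nonnegative lower semicontinuous $g$.

Choose $C$ and $t_0$ such that $\bar f\le C\,1_{t<t_0}$, and take $g=C\,1_{t<t_0}-\bar f$. By Lemma \ref{mass}, $\limsup\bar\xi_B(1_{t<t_0})\le\bar\xi(1_{t<t_0})<\infty$. Hence $\limsup\xi_B(f)\le\xi(f)$, and so $\xi_B(f)\to\xi(f)$.

The function $\phi_\infty$ is continuous on the compact space $\mathrm{Sym}^4\PP^2(\R)$, and it vanishes outside $Y(\R)$. So the set $\{\epsilon<t\le\phi_\infty(x)\}$ is relatively compact in $Y(\R)\times(0,\infty)$, and its boundary is a null set. Its $\xi_B$-measure therefore converges to its $\xi$-measure. By Proposition \ref{upper}(b) and (\ref{Msum}), the part of $\{t\le\phi_\infty(x)\}$ on which $t\le\epsilon$ has $\xi_B$-measure $O(\epsilon^{1/4})$. Letting $\epsilon\to0$, we obtain
$$
\frac{N_4(B;a,b)}{(b-a)B^3\log B}=\xi_B\{t\le\phi_\infty(x)\}\longrightarrow\frac{\tau_f}6\int_{Y(\R)}\phi_\infty|\omega|_\infty=\frac\tau6 .
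$$
Thus we have shown:

\begin{Prop}\label{large}
The formula $(\ref{refined})$ holds for $n=4$ and $2<a<b<3$.
\end{Prop}

\section{Asymptotic formula for $N_n(B)$}\label{Proof}

We now prove Theorem \ref{main}. Let $\epsilon>0$. By Proposition \ref{upper}(a) and (\ref{Msum}), the fields with $B^{2-\epsilon}<d_K\le B^{2+\epsilon}$ or $d_K>B^{n-1-\epsilon}$ contribute $O(B^3(1+\epsilon\log B))$ points. All other fields are covered by Propositions \ref{small} and \ref{large}. Letting $\epsilon\to0$ gives (\ref{refined}) for all $0\le a<b\le n-1$, and also the formula for $N_n(B)$. \qed

\medskip
There are $O(X^{1/2})$ cyclic cubic fields with $d_K\le X$, and $\kappa_K\ll(\log d_K)^2$. By (\ref{cubicbound}), these fields contribute $O(B^3)$ points in all. A closed point $x$ of degree $3$ consists of three geometric points, each of absolute Weil height $H(x)^{1/3}$. Hence we obtain the following sharp form of Guignard's bound over $\Q$.

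\begin{Cor}\label{cubic}
The number of points of $\PP^2(\overline\Q)$ of degree $3$ and absolute Weil height at most $T$ which do not lie on a line defined over $\Q$ is asymptotic to $3\tau T^9\log T$, where $\tau$ is the Tamagawa number of $\cH_3$.
\end{Cor}

\begin{Rmk}
For $n=2$, the formulas (\ref{local}) give $\tau_\infty=72+6\pi^2$ and $\tau_f=\zeta(3)^{-2}$. Then $\tau/3$ is Schmidt's constant in (\ref{schmidt}).
\end{Rmk}

\begin{Rmk}
Our argument gives no explicit error term, and it does not cover $n\ge5$. Five points in the plane have moduli, so $PGL_3$ no longer has a dense orbit, and Lemma \ref{mass} has no direct analogue.
\end{Rmk}

\section{Appendix: conics containing a line modulo $q$}

\begin{Prop}\label{balanced}
Fix $\eta>0$, and let $1\le M\le B$. The number of pairs $(q,\ell)$, where $q\in[M,2M]$ is squarefree, $\ell$ is a line modulo $q$, and $\lambda_6(\Lambda_\ell)>q^{1/2}B^\eta$, is $O(M^3B^{-\eta})$.
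\end{Prop}

\begin{proof}
Pair the form $\sum_{i\le j}a_{ij}X_iX_j$ with the symmetric matrix $W=(w_{ij})$ by $\sum_{i\le j}a_{ij}w_{ij}$. The product of two linear forms $\ell,\ell'$ then pairs to ${}^t\ell'W\ell$. So $q$ times the dual of $\Lambda_\ell$ is the set of integral $W$ with $W\ell\equiv0\pmod q$. For each pair in the statement, there is therefore such a $W\ne0$ with entries at most $U$, where $U\asymp M^{1/2}B^{-\eta}$. We count the triples $(W,q,\ell)$.

Write $q=q_0q_1q_2$, where $q_i$ is the product of the primes $p\mid q$ modulo which $W$ has rank $i$. Given $W$ and $q$, there are $O(B^\epsilon q_0^2q_1)$ choices of $\ell$. Write $W=q_0W'$, and let $U'=U/q_0\ge1$. We now denote the entries of $W'$ by $w_{ij}$.

\emph{Case 1. $W$ has rank $3$.} Here $q_1^2q_2$ divides $\det W'\ne0$. So $q_1\ll U'^{3/2}$, and $W'$ leaves $O(B^\epsilon)$ choices for $q_2$. Since $w_{ij}^2\equiv w_{ii}w_{jj}\pmod{q_1}$, the diagonal determines $W'$ modulo $q_1$ in $O(B^\epsilon)$ ways. The contribution is
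$$
\ll B^\epsilon\sum_{q_0}q_0^2\sum_{q_1\ll U'^{3/2}}q_1U'^3(1+U'/q_1)^3\ll B^\epsilon\sum_{q_0}q_0^2U'^6\ll B^\epsilon U^6 .
$$

\emph{Case 2. $W$ has rank $2$.} Some principal minor of $W'$ is nonzero, say $\Delta=w_{11}w_{22}-w_{12}^2$. The equation $\det W'=0$ reads
$$
w_{22}w_{13}^2-2w_{12}w_{13}w_{23}+w_{11}w_{23}^2=w_{33}\Delta .
$$
The left side is a nondegenerate binary form in $w_{13},w_{23}$. So the equation has $O(B^\epsilon)$ solutions of size at most $U'$ if $w_{33}\ne0$, and $O(U')$ if $w_{33}=0$. Thus there are $O(B^\epsilon U'^4)$ matrices $W'$. Moreover $q_1\mid\Delta$ and $q_2\ll M/q_0q_1$. The contribution is
$$
\ll B^\epsilon\sum_{q_0}q_0MU'^4\ll B^\epsilon MU^4 .
$$

\emph{Case 3. $W$ has rank $1$.} Then $W'$ is an integer multiple of $v\,{}^tv$ for an integral vector $v$, and there are $O(U'^{3/2})$ such matrices. Also $q_2=1$ and $q_1\ll M/q_0$. The contribution is
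$$
\ll B^\epsilon\sum_{q_0}M^2U'^{3/2}\ll B^\epsilon M^2U^{3/2}.
$$

Each of the three bounds is $O(M^3B^{\epsilon-3\eta/2})$.
\end{proof}

\end{document}
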